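# Exact limits of dimension reduction for model-based clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well the clustering subspace of a Gaussian mixture can be estimated when the number of variables $p$ is proportional to the sample size $n$ and the covariance structure is unknown. The answer is given by the maximizer of an explicit function of a $d\times d$ matrix, where $d$ is the dimension of the subspace. It holds for any fixed number of components and for unequal covariances. No method does better uniformly over the unknown parameters, and the limit is attained by the leading eigenvectors of a kernel matrix that requires no knowledge of the mixture. The noise variables act exactly as an inflation of the within-cluster covariances, and the clusters become visible abruptly at a critical value of $p/n$. The same formula covers partially labelled data and sufficient dimension reduction in regression. The limits are statistical: the optimal estimator is not claimed to be computationally efficient.

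## 1 Introduction

In model-based clustering the observations are treated as a sample from a mixture $f(x)=\sum_{g=1}^G\pi_g\phi(x\mid\mu_g,\Sigma_g)$ on $\mathbb R^p$, and each component is identified with a cluster. Often the component label $Y$ is related to $X$ only through a few linear combinations, so that $Y\perp X\mid\beta^\top X$ for a $p\times d$ matrix $\beta$.

Scrucca (2010), building on sliced inverse regression (Li, 1991), proposed to estimate $\beta$ from the means and covariances of a fitted mixture. The resulting GMMDR directions are affine invariant, and they serve both to plot the data and to refit the clusters. His simulations show the accuracy falling as $p$ grows relative to $n$. This raises the question of how much of the clustering structure any method can recover.

In this paper we answer the question exactly when $d$ is fixed and $p/n\to\gamma\in(0,1)$. The best possible plot is described by a single positive semidefinite matrix $R_*$. When $R_*$ is invertible, a new observation placed on that plot behaves as a draw from the true $d$-dimensional mixture with $R_*^{-1}$ added to every covariance matrix. When $R_*=0$, no affine invariant method does better than guessing.

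In Section 2 we state the limit and its consequences for clustering. In Section 3 we show that it can be attained without knowing the mixture. Section 4 works out two examples, and the final section discusses what remains open. Proofs are given in the Appendix.

## 2 Dimension reduction with many noise variables

When the covariance is unknown, principal components can miss the clusters entirely (Chang, 1983). Exact results for $n$ proportional to $p$ have largely avoided this difficulty by taking the noise covariance as known.

For spherical mixtures, Lesieur et al. (2016) derived the optimal accuracy by methods of statistical physics, Banks et al. (2018) bounded the threshold, and Miolane (2017) proved the formula. Computational questions in that model are still being studied (Carpentier and Verzelen, 2026). Reimann and Van den Broeck (1996) gave a non-rigorous formula for one non-Gaussian direction in otherwise white data. In regression with a white Gaussian design, Barbier et al. (2019) settled the case of one index, and Aubin et al. (2018) treated several indices under a technical hypothesis.

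For unknown covariance the closest work is Davis, Díaz and Wang (2021), on two groups with a common covariance. They reduce the problem by invariance to the column space of the data. They obtain the optimal error rate with $n$ of order $p$ up to logarithmic factors, and give evidence that efficient algorithms need $n$ of order $p^2$. Anderson et al. (2024) give reductions for more components, with sample sizes polynomial in $p$. To our knowledge, neither the exact threshold nor the optimal accuracy in the proportional regime was known, even for two groups.

Our proof uses the cavity scheme of Aizenman, Sims and Starr (2003) and an interpolation in the manner of Guerra (2003). These were adapted to inference by Coja-Oghlan et al. (2018) and Lelarge and Miolane (2019). We also use information increments as in Reeves and Pfister (2019), and the passage to the orthogonal complement found in Bandeira, Kunisky and Wein (2020).

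### 2.1 The model and the quality of a reduction

If $Y\perp X\mid\beta^\top X$ in a Gaussian mixture, the regression of $X$ on $\beta^\top X$ is the same in every component (Cook and Forzani, 2009). Standardizing $\beta^\top X$ and the residual gives

$$x_i=b+M\begin{pmatrix}S_i\\ Z_i\end{pmatrix},\qquad i=1,\dots,n. \tag{1}$$

Here the scores $S_i\in\mathbb R^d$ follow a Gaussian mixture, the $Z_i\sim N(0,I_{p-d})$ are independent noise, and the vector $b$ and the nonsingular matrix $M$ are unknown. This includes every mixture with a common covariance, and the variable selection model of Raftery and Dean (2006). The dimension $d$ need not be minimal.

We also allow an observed auxiliary variable $T_i$. It is absent in clustering. It may be a label that is sometimes missing, or a response in a regression. The pairs $(S_i,T_i)$ are independent copies of a fixed pair $(S,T)$, and are independent of the $Z_i$. We write $\mathrm{MI}$ for mutual information and $\mathrm{KL}$ for Kullback–Leibler divergence.

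**Assumption A.** $\mathrm ES=0$, $\mathrm{Var}(S)=I_d$, the density of $S$ is bounded by a multiple of a normal density, and $\mathrm{MI}(S;T)<\infty$.

Any standardized finite mixture of nonsingular normals satisfies this assumption, with or without labels.

Let $\mathbf X$, $\mathbf S$ and $\mathbf T$ collect the $n$ observations by rows, and let a tilde denote centring of the columns. Let $W$ be the column space of $\tilde{\mathbf X}$, and put $U=\tilde{\mathbf S}(\tilde{\mathbf S}^\top\tilde{\mathbf S})^{-1/2}$.

**Definition 1.** A *reduction* is a subspace $\mathcal V\subset\mathbb R^n$ computed from $(\mathbf X,\mathbf T)$, possibly with randomization, whose dimension is bounded as $n\to\infty$. Its *overlap* is
$$Q(\mathcal V)=U^\top\Pi_{\mathcal V}U,$$
where $\Pi_{\mathcal V}$ is the orthogonal projector. A procedure is *invariant* if it is unaffected by nonsingular affine transformations of the variables.

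The main example is the span of the plotted variables $\tilde{\mathbf X}\hat\beta$. The eigenvalues of $Q(\mathcal V)$ are then the squared canonical correlations between the plot and the true scores. An invariant reduction depends on $\mathbf X$ only through $W$.

### 2.2 The best attainable subspace

From now on $Z$ denotes an independent standard normal vector of the appropriate length.

**Definition 2.** For $\delta\in(0,1)$ and a $d\times d$ matrix $R\succeq0$, let $\mathcal I(R)=\mathrm{MI}(S;R^{1/2}S+Z\mid T)$ and
$$\Phi_\delta(R)=\frac\delta2\log\det\Big(I+\frac R\delta\Big)-\mathcal I(R),\qquad F(\delta)=\max_{R\succeq0}\Phi_\delta(R). \tag{2}$$

**Theorem 1.** *Under Assumption A, $F$ is finite, convex and nondecreasing. Suppose that $p/n\to\gamma\in(0,1)$ and that $F$ is differentiable at $\delta=1-\gamma$, which excludes at most countably many $\gamma$. Then $\Phi_\delta$ has a unique maximizer $R_*$. With $Q_*=R_*(\delta I+R_*)^{-1}$, the following hold.*

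*(a) Every sequence of invariant reductions satisfies $Q(\mathcal V)\preceq Q_*+o_P(1)I$.*

*(b) The $d$ leading eigenvectors of $\mathrm E[UU^\top\mid W,\mathbf T]$ span an invariant reduction with $Q(\mathcal V)\to Q_*$ in probability.*

*(c) For every sequence of reductions, invariant or not, there are parameters $(b_n,M_n)$ under which $Q(\mathcal V)\preceq Q_*+o_P(1)I$.*

The performance of an invariant reduction does not depend on $(b,M)$, so $Q_*$ is the asymptotic minimax overlap. The bound is in the matrix order. One plot is therefore optimal in all directions at once, and adding further directions gains nothing.

**Remark 1.** The function
$$J(R)=\tfrac12\log\det(I+R)-\mathcal I(R) \tag{3}$$
is the divergence of $\big((I+R)^{-1/2}(R^{1/2}S+Z),\,T\big)$ from $N(0,I)\otimes\mathrm{law}(T)$. Without $T$, it is the negentropy of a noisy view of the clusters. Thus (2) is a projection pursuit index minus an explicit penalty, which depends only on $p/n$ and $R$.

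### 2.3 Clustering on the estimated subspace

Let $Y$ be a label with finitely many values, distributed jointly with $(S,T)$ and independent of the noise variables. Let $e_*$ be the Bayes error for predicting $Y$ from $(R_*^{1/2}S+Z,\,T)$.

Suppose that $T$ is absent and that $S$ has components $N(m_g,\Omega_g)$. If $R_*$ is invertible, then $e_*$ is the Bayes error of the mixture with components $N(m_g,\Omega_g+R_*^{-1})$.

**Theorem 2.** *Under the conditions of Theorem 1, let $x_{n+1}$ be a new observation.*

*(a) Let $V=\tilde{\mathbf X}\hat\beta$ be an orthonormal basis of an invariant reduction with overlap tending to $Q_*$, and put $C=V^\top U$. Then*
$$\sqrt{\delta n}\,\hat\beta^\top(x_{n+1}-\bar x)=\sqrt\delta\,CS_{n+1}+(I-CC^\top)^{1/2}Z+o_P(1). \tag{4}$$
*The maximum a posteriori rule of this projected model, given $C$ and $T_{n+1}$, has error tending to $e_*$.*

*(b) Every invariant rule that predicts $Y_{n+1}$ from $(x_i,T_i)_{i\le n+1}$ has error at least $e_*-o(1)$. This remains true if its output labels are permuted using $W$, $\mathbf T$, and the true scores and labels of the first $n$ observations.*

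Part (b) applies to rules that use all $p$ variables. So the reduction of Theorem 1(b) loses no usable clustering information.

**Proposition 1.** *Let $S$ be a non-normal finite mixture of nonsingular normals, let $T$ be absent, and put $\gamma_c=\sup\{\gamma:F(1-\gamma)>0\}$. Then $0<\gamma_c<1$. For $\gamma>\gamma_c$ we have $R_*=0$ and $e_*=1-\max_g\pi_g$. For $\gamma<\gamma_c$, the norms of all maximizers in (2) are bounded below by a positive constant that does not depend on $\gamma$.*

The transition in unsupervised clustering is therefore always discontinuous.

## 3 Estimation of the directions when the mixture is unknown

The kernel matrix in Theorem 1(b) depends on the law of $S$. For clustering this dependence can be removed. Take a prior on Gaussian mixtures in $\mathbb R^d$ that gives positive mass to every $G$ and, given $G$, has a positive continuous density on the parameters.

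> **Algorithm:** estimation of the clustering subspace
>
> 1. Draw $k$ uniformly from $\{1,\dots,\lfloor\sqrt n\rfloor\}$, and append $k$ independent standard normal variables to the data. Let $W^+$ be the centred column space of the result.
> 2. Compute the posterior mean $\bar H$ of $UU^\top$ given $W^+$.
> 3. Regress the $d$ leading eigenvectors of $\bar H$ on $\tilde{\mathbf X}$. The coefficients are the estimated directions, and the fitted values span the reduction.

**Theorem 3.** *Let $S$ be any finite mixture of nonsingular normals, let $T$ be absent, and let $\gamma$ be as in Theorem 1. The reduction produced by the algorithm has overlap tending to $Q_*$ in probability. The $d$ largest eigenvalues of $\bar H$ converge in probability to those of $Q_*$, and the remaining ones converge to zero.*

**Remark 2.** The eigenvalues of $\bar H$ thus estimate the squared canonical correlations between the plot and the unobserved scores. The number of directions worth retaining is the rank of $Q_*$, which can be smaller than $d$.

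## 4 Examples

Consider two equally likely groups with a common covariance and Mahalanobis distance $\Delta$ between the means. Then $d=1$ and $S=\rho Y+\sqrt{1-\rho^2}\,Z$, where $Y=\pm1$ and $\rho^2=\Delta^2/(4+\Delta^2)$.

### 4.1 Two labelled groups

Let $T=Y$ in the training sample. Then $\mathcal I(r)=\frac12\log\{1+(1-\rho^2)r\}$, and (2) is maximized at $r_*=\delta\Delta^2/(4\gamma)$. By (4), an unlabelled new point projected on the optimal direction is misclassified with limiting probability
$$\Pr\bigg\{Z>\frac\Delta2\sqrt{\frac{1-\gamma}{1+4\gamma/\Delta^2}}\bigg\}.$$
This is the classical formula of Deev and Raudys for Fisher's linear discriminant (see Raudys and Young, 2004). It provides an independent check on (2).

### 4.2 Two unlabelled groups

Put $c=r/(1+r)$. Then (2) becomes
$$J+\frac\gamma2\log(1-c)+\frac\delta2\log\Big(1+\frac{\gamma c}\delta\Big),$$
where $J$ is the negentropy of $\sqrt{c\rho^2}\,Y+\sqrt{1-c\rho^2}\,Z$. As $\Delta\to0$, the fourth cumulant gives $J\sim(c\rho^2)^4/12$. Hence
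$$\gamma_c\sim\frac{\rho^8}6\max_{0<c<1}\frac{c^4}{-\log(1-c)-c}\approx0.084\,\rho^8 .$$

Weakly separated groups therefore require about $3.0\times10^3\,\Delta^{-8}$ observations per variable. With a known covariance, the first principal component is already informative at $16\,\Delta^{-4}$ observations per variable.

## 5 Conclusion

We have found the exact limit of dimension reduction for model-based clustering when $p$ and $n$ are comparable and the covariance structure is unknown. One variational problem in $d$ dimensions gives the best plot, the number of useful directions, the best error rate, and the point at which clustering becomes possible. Taking $S$ normal and $T$ a response gives the corresponding limit for regression with several indices and an unknown design covariance.

Computing the kernel matrix requires a high-dimensional integral. The evidence in Davis, Díaz and Wang (2021) suggests that, without labels, efficient algorithms cannot in general reach the limit. We have not treated growing $d$, non-normal noise variables, or the exceptional values of $\gamma$ at which $F$ has a corner.

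## Appendix

### A.1 Auxiliary results

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. We use three standard facts.

* *Donsker–Varadhan formula.* $\mathrm{KL}(P\|P')=\sup_f\{\mathrm E_Pf-\log\mathrm E_{P'}e^f\}$, the supremum being over bounded $f$.
* *Gaussian channel identities.* Let $\zeta_\tau=\sqrt\tau\,x+Z$, where $x$ has finite fourth moments, and let $\Lambda_\tau=\mathrm{Var}(x\mid\zeta_\tau)$. Then $\frac{d}{d\tau}\mathrm{MI}(x;\zeta_\tau)=\frac12\mathrm E\,\mathrm{tr}\,\Lambda_\tau$ (Guo, Shamai and Verdú, 2005), and $\frac d{d\tau}\mathrm E\,\mathrm{tr}\,\Lambda_\tau=-\mathrm E\|\Lambda_\tau\|_F^2$ (Payaró and Palomar, 2009).
* *Wishart projection.* If $\Omega\sim\mathrm{Wishart}_k(\nu,I)$ with $\nu\ge k$, and $B$ is $d\times k$ of rank $d$, then $(B\Omega^{-1}B^\top)^{-1}\sim\mathrm{Wishart}_d(\nu-k+d,(BB^\top)^{-1})$ (Muirhead, 1982, Theorem 3.2.11).

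**Properties of $F$.** Let $J_0=\mathrm{KL}(\mathrm{law}(S,T)\,\|\,N(0,I)\otimes\mathrm{law}(T))$, which is finite by Assumption A. Data processing gives $J(R)\le J_0$, so
$$\Phi_\delta(R)\le J_0-\frac{1-\delta}2\log\det(I+R)+\frac{d\delta}2\log\frac1\delta .$$
Maximizers therefore exist and are bounded, locally uniformly in $\delta$. Also $F\ge\Phi_\delta(0)=0$.

Each $\Phi_\delta(R)$ is nondecreasing in $\delta$. Each $\Phi_\delta(\delta R)$ is convex in $\delta$, because $\tau\mapsto\mathcal I(\tau R)$ is concave. So $F$ is nondecreasing and convex.

For symmetric $0\preceq H\preceq I$ of any size, put
$$\kappa(H)=-\tfrac12\{\mathrm{tr}\,H+\log\det(I-H)\}.$$
The Hessian of $\kappa$ is at least one half of the identity. Thus, for $H_0\prec I$,
$$\kappa(H)\ge\kappa(H_0)+\tfrac12\mathrm{tr}\{H_0(I-H_0)^{-1}(H-H_0)\}+\tfrac14\|H-H_0\|_F^2. \tag{5}$$
Write $Q_R=R(\delta I+R)^{-1}$. Then $\partial_\delta\Phi_\delta(R)=\kappa(Q_R)$. Hence $\kappa(Q_R)=F'(\delta)$ for every maximizer $R$, whenever $F'(\delta)$ exists.

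**The scores.** The law of large numbers gives
$$\mathrm E\|U-\mathbf S/\sqrt n\|_F^2\to0. \tag{6}$$
Also, each moment of $\|(\tilde{\mathbf S}^\top\tilde{\mathbf S}/n)^{-1}\|$ is bounded for large $n$. To see this, split the rows into blocks of a fixed large size. The scatter matrix dominates the sum of the within-block scatter matrices, so operator convexity of the inverse reduces the claim to one block. For one block it follows from Assumption A and the moments of the inverse Wishart law.

**The data as linear constraints.** Let $E_n\subset\mathbb R^n$ be the space of centred vectors. Given $\mathbf S$, let $a_1,a_2,\dots$ be independent $N(0,I-UU^\top)$ vectors in $E_n$, independent of $\mathbf T$. Put $A_j=(a_1,\dots,a_j)$, and let $W_j$ be their orthogonal complement in $E_n$.

Given $\mathbf S$, both $W$ and $W_{n-1-p}$ are uniform among the $p$-dimensional subspaces of $E_n$ containing the columns of $U$. We identify them, and note that $(n-1-p)/n\to\delta$.

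By Gram–Schmidt, $A_j$ consists of $W_j$, a uniform orthonormal basis of its complement, and an independent Bartlett factor. The last two carry no information about $(\mathbf S,\mathbf T)$. Define
$$K_n(j)=\mathrm{KL}\big(\mathrm{law}(A_j,\mathbf T)\,\big\|\,N(0,I_{E_n})^{\otimes j}\otimes\mathrm{law}(\mathbf T)\big).$$
Then
$$K_n(j)\le nJ_0+O(\log n),\qquad j\le n-1-d. \tag{7}$$
Indeed, $(W_j,\mathbf T)$ contributes at most $nJ_0$ by data processing, since normal scores independent of $\mathbf T$ give a uniform $W_j$. The Bartlett factor contributes terms $\mathrm{KL}(\chi^2_\nu\|\chi^2_{\nu+d})=O(1/\nu)$ with distinct values of $\nu$.

For a $\sigma$-field $\mathcal D$, put
$$\hat U=\mathrm E[U\mid\mathcal D],\qquad\hat Q=\hat U^\top\hat U,\qquad H=\mathrm E[UU^\top\mid\mathcal D]=\hat U\hat U^\top+\Gamma,$$
so that $\Gamma\succeq0$. The matrix $\mathrm E\hat Q$ increases with $\mathcal D$. For a $\mathcal D$-measurable subspace $\mathcal V$,
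$$\mathrm E\big[\|\Pi_{\mathcal V}(U-\hat U)\|_F^2\mid\mathcal D\big]\le\dim(\mathcal V)\,\|\Gamma\|. \tag{8}$$
Call $a$ a *fresh constraint* if, given $\mathbf S$, it is $N(0,I-UU^\top)$ and independent of $\mathcal D$.

**Lemma 1.** *For a fresh constraint $a$,*
$$\mathrm{KL}\big(\mathrm{law}(a\mid\mathcal D)\,\|\,N(0,I)\big)\ge\kappa(\hat Q)+\tfrac14\|\Gamma\|_F^2 .$$
*Moreover, let $P_1,P_2$ be mixtures of laws $N(0,I-\Pi)$, with $\Pi$ a projector, and let their covariances be $I-H_1$ and $I-H_2$. Then $\|H_1-H_2\|^2\le12\,\mathrm{KL}(P_1\|P_2)$.*

*Proof.* Given $\mathcal D$, the vector $a$ has mean zero and covariance $I-H$. The normal law maximizes entropy, so the divergence is at least $\kappa(H)$. Now apply (5) with $H_0=\hat U\hat U^\top$, which has the same nonzero eigenvalues as $\hat Q$.

For the second claim, let $x$ be a unit vector and let $p_1,p_2$ be densities with respect to a common measure. By Cauchy–Schwarz,
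$$|x^\top(H_1-H_2)x|^2\le2\int(x^\top a)^4(p_1+p_2)\cdot\int(\sqrt{p_1}-\sqrt{p_2})^2\le12\,\mathrm{KL}(P_1\|P_2).\qquad\square$$

**Adding an observation.** Write $E_{n+1}=E_n\oplus\mathbb Re$, with $e$ a unit vector. The centred scores of $n+1$ observations consist of $\tilde{\mathbf S}$ and the extra row $S'=\sqrt{n/(n+1)}\,(S_{n+1}-\bar S)$. With a fresh constraint $a$ and an independent chi variable $\chi_{m+1}$, put
$$w=(\tilde{\mathbf S}^\top\tilde{\mathbf S})^{-1/2}S',\qquad\chi=\frac{\chi_{m+1}}{\sqrt{1+|w|^2}},\qquad v=a+\chi Uw. \tag{9}$$

A constraint for the larger sample is a standard normal vector $(a',c)$ conditioned on $U^\top a'+cw=0$. Thus $c\sim N(0,(1+|w|^2)^{-1})$, and $a'+cUw$ is an independent constraint for the smaller sample.

Take $m+1$ such constraints and rotate them so that their last coordinates become $(0,\dots,0,-\chi)$. They become $(a_1,0),\dots,(a_m,0),(v,-\chi)$. The original direction of the vector of last coordinates is uniform and independent of the rest, under the reference law as well. Hence the centred column space of the $n+1$ observations is
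$$\{(x,t):x\in W_m,\ v^\top x=\chi t\}, \tag{10}$$
and the chain rule gives
$$K_{n+1}(m+1)-K_n(m)=\mathrm E\,\mathrm{KL}\big(\mathrm{law}(\chi,v,T_{n+1}\mid A_m,\mathbf T)\,\|\,P_0\big). \tag{11}$$
Here $P_0$ is the product of the law of $\chi_{m+1}$, the law $N(0,I_{E_n})$, and the law of the auxiliary variable.

For $0\preceq Q\preceq I$, let
$$h_Q=\sqrt\delta\,Q^{1/2}S+(I-Q)^{1/2}Z,\qquad\psi(Q)=\mathrm{KL}\big(\mathrm{law}(h_Q,T)\,\|\,N(0,I)\otimes\mathrm{law}(T)\big).$$
For $Q\prec I$ and $R=\delta Q(I-Q)^{-1}$, computing the entropy of $h_Q$ gives
$$\psi(Q)=-\mathcal I(R)-\tfrac12\log\det(I-Q)-\tfrac{1-\delta}2\mathrm{tr}\,Q .$$
Therefore
$$\psi(Q)-(1-\delta)\kappa(Q)=\Phi_\delta(R)\le F(\delta). \tag{12}$$

**Lemma 2.** *Let $m/n\to\delta\in(0,1)$. Suppose that $a$ is fresh, and that $(S_{n+1},T_{n+1})$ and $\chi_{m+1}$ are independent of $(\mathbf S,\mathcal D,a)$. If $\mathrm E\|\Gamma\|\to0$, then*
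$$\mathrm E\,\mathrm{KL}\big(\mathrm{law}(\chi,v,T_{n+1}\mid\mathcal D)\,\|\,P_0\big)\le\mathrm E\,\psi(\hat Q)+o(1).$$

*Proof.* Write $T'=T_{n+1}$. The left side equals
$$\mathrm E\,\mathrm{KL}\big(\mathrm{law}(\chi,v,T'\mid\mathbf S)\,\|\,P_0\big)-\mathrm{MI}(\mathbf S;\chi,v,T'\mid\mathcal D). \tag{13}$$

*The first term.* Put $\omega=U^\top v=\chi w$. The moment bounds above give $\omega-\sqrt\delta S_{n+1}\to0$ in $L^2$ and $\mathrm E|w|^4=O(n^{-2})$. Given $\mathbf S$, the rest of $v$ is an independent standard normal vector and contributes nothing.

Changing variables from $(\chi,w)$ to $(\chi,\omega)$ writes the first term as
$$-\mathrm h(w\mid\mathbf S,T')-d\,\mathrm E\log\chi+\frac d2\log2\pi+\frac12\mathrm E|\omega|^2+\frac{m+1}2\mathrm E\Big[\log(1+|w|^2)-\frac{|w|^2}{1+|w|^2}\Big],$$
where $\mathrm h$ is differential entropy. The last summand is $O(m\,\mathrm E|w|^4)=o(1)$. Jensen's inequality for $\log\det$ gives $-\mathrm h(w\mid\mathbf S,T')\le-\mathrm h(S\mid T)+\frac d2\log(n+1)$. Also $\mathrm E\log\chi=\frac12\log(\delta n)+o(1)$. So the first term is at most $\psi(I)+o(1)$.

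*The second term.* Let $f(x,t)$ be bounded, and Lipschitz in $x$ uniformly in $t$. Let $U^1,U^2$ be independent draws from $\mathrm{law}(U\mid\mathcal D)$, and let $\langle\cdot\rangle$ average over them. By Donsker–Varadhan, the mutual information in (13) is at least
$$\mathrm Ef(\omega,T')-\mathrm E\log\big\langle e^{f(U^{1\top}v,\,T')}\big\rangle. \tag{14}$$

Write $\hat U=O\hat Q^{1/2}$, where $O$ is $\mathcal D$-measurable with orthonormal columns in $E_n$, and put $h=O^\top v$. By (8), the product of $O^\top$ with any of $U,U^1,U^2$ is $\hat Q^{1/2}+o_P(1)$. Similarly, the Gram matrix between any two distinct members of this triple is $\hat Q+o_P(1)$.

Given everything except $a$, the vector $(h,U^{1\top}v,U^{2\top}v)$ is normal. By (9), its mean and covariance agree up to $o_P(1)$ with those of
$$h=\sqrt\delta\,\hat Q^{1/2}S_{n+1}+(I-\hat Q)^{1/2}Z_0,\qquad U^{i\top}v=\hat Q^{1/2}h+(I-\hat Q)^{1/2}Z_i\quad(i=1,2), \tag{15}$$
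where $Z_0,Z_1,Z_2$ are independent standard normal vectors.

Let $\bar f_Q(h,t)=\mathrm E\exp f(Q^{1/2}h+(I-Q)^{1/2}Z,\,t)$. Expanding the square and using (15) for each of the three bounded Lipschitz terms gives
$$\mathrm E\big\{\langle e^f\rangle-\bar f_{\hat Q}(h,T')\big\}^2\to0.$$
So we may replace $\langle e^f\rangle$ in (14) by $\bar f_{\hat Q}(h,T')$, with $h$ as in (15).

Let $\mathrm E_0$ denote expectation under $N(0,I_d)\otimes\mathrm{law}(T)$. For every $Q$, Donsker–Varadhan gives
$$\mathrm E\log\bar f_Q(h_Q,T)\le\psi(Q)+\log\mathrm E_0\bar f_Q=\psi(Q)+\log\mathrm E_0e^f .$$
Thus (14) is at least $\mathrm Ef(\sqrt\delta S,T)-\log\mathrm E_0e^f-\mathrm E\psi(\hat Q)-o(1)$. The supremum of the first two terms over our class of $f$ is $\psi(I)$. Substituting in (13) proves the lemma. $\square$

**Lemma 3.** *If $m/n\to\delta\in(0,1)$, then $K_n(m)/n\to F(\delta)$. Moreover, for each maximizer $R$ of $\Phi_\delta$ there are $\tau_n\to0$ with the following property. Let $\zeta^R$ have rows $\sqrt{\tau_n}R^{1/2}S_i+Z_i'$, with independent standard normal $Z_i'$. Then $\mathrm E\hat Q\succeq Q_R-o(1)I$ for every $\mathcal D\supseteq\sigma(A_m,\mathbf T,\zeta^R)$.*

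We call $\zeta^R$ the *hint* for $R$. It satisfies $\mathrm{MI}(\mathbf S;\zeta^R)\le n\tau_n\mathrm{tr}(R)/2=o(n)$.

*Proof. Upper bound.* Denote the given sequence by $(n_0,m_0)$, put $\gamma=1-\delta$, and fix $\alpha\in(0,1)$. Let $\varepsilon$ be uniform on $[0,n_0^{-1/2}]$, and adjoin $\sqrt\varepsilon S_i+Z_i'$ to each $T_i$. Let $K'$ be the resulting divergence, averaged over $\varepsilon$. Then $K'\ge K$, and (7) holds for $K'$ with $J_0+o(1)$ in place of $J_0$.

Let $\mathcal D$ be generated by $\varepsilon$, $A_m$ and the enlarged auxiliary variables. Put $\Lambda=\mathrm{Var}(\mathrm{vec}\,\mathbf S\mid\mathcal D)$. Integrating the second channel identity over $\varepsilon$ gives $\mathrm E\|\Lambda\|_F^2\le nd\sqrt{n_0}$. Hence, by (6),
$$\mathrm E\|\Gamma\|\le\frac{2d}n\mathrm E\|\Lambda\|_F+2\,\mathrm E\|U-\mathbf S/\sqrt n\|_F^2\to0,$$
uniformly in $m$ and in $\alpha n_0\le n\le n_0$.

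The adjoined variable of observation $n+1$ increases (11) by at most its mutual information with $S_{n+1}$, which is at most $d\varepsilon/2$. Lemmas 1 and 2 therefore give, uniformly over this range of $n$ and over $m=\delta n+o(n_0)$,
$$K'_{n+1}(m+1)-K'_n(m)\le\mathrm E\psi(\hat Q)+o(1),\qquad K'_n(m+1)-K'_n(m)\ge\mathrm E\kappa(\hat Q).$$
Both inequalities involve the same $\hat Q$, and the second shows that $\hat Q\prec I$ almost surely. By (12),
$$K'_{n+1}(m+1)\le\delta K'_n(m)+\gamma K'_n(m+1)+F(\delta)+o(1).$$

Iterate this inequality along the random walk that starts at $(n_0,m_0)$, lowers $n$ by one at each step, and lowers $m$ by one with probability $\delta$. Stop when $n$ reaches $\alpha n_0$, or when $|m-\delta n|$ exceeds a threshold of order $o(n_0)$. By Kolmogorov's inequality, the threshold can be chosen so that the second event has probability $o(1)$. Using (7) at the stopping point, we obtain
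$$\limsup K_{n_0}(m_0)/n_0\le F(\delta)+\alpha J_0 .$$
Now let $\alpha\to0$.

*Lower bound.* Fix any $R\succeq0$. Let $\zeta_\tau$ have rows $\sqrt\tau R^{1/2}S_i+Z_i'$, and let $\hat Q_{j,\tau}$ correspond to $\sigma(A_j,\mathbf T,\zeta_\tau)$. Put
$$\Psi(j,\tau)=K_n(j)-\mathrm{MI}(\mathbf S;\zeta_\tau\mid A_j,\mathbf T),$$
so that $\Psi(0,1)=-n\mathcal I(R)$ and $\Psi(m,0)=K_n(m)$. The chain rule and Lemma 1 give
$$\Psi(j+1,\tau)-\Psi(j,\tau)=\mathrm E\,\mathrm{KL}\big(\mathrm{law}(a_{j+1}\mid A_j,\mathbf T,\zeta_\tau)\,\|\,N(0,I)\big)\ge\mathrm E\kappa(\hat Q_{j,\tau}).$$
The first channel identity and (6) give, uniformly in $j$ and $\tau$,
$$-\partial_\tau\Psi(j,\tau)=\frac n2\mathrm E\,\mathrm{tr}\{R(I-\hat Q_{j,\tau})\}+o(n).$$

Differentiate $\mathrm E\Psi(B_t,1-t)$ in $t$, where $B_t\sim\mathrm{Bin}(m,t)$. The derivative of the binomial weights contributes $m$ times the increment in $j$, evaluated at $j\sim\mathrm{Bin}(m-1,t)$. For $0<t<1$ these two binomial laws are within $o(1)$ in total variation.

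Bound $\kappa$ from below by (5) with $H_0=Q_R$. Since $\delta Q_R(I-Q_R)^{-1}=R$, the terms linear in $\hat Q$ cancel. The constant terms sum to $\frac\delta2\log\det(I+R/\delta)$. Integrating in $t$, with dominated convergence for the bounded errors, we obtain
$$\frac{K_n(m)}n\ge\Phi_\delta(R)+\frac\delta4\int_0^1\mathrm E\|\hat Q_{B_t,1-t}-Q_R\|_F^2\,dt-o(1).$$
This proves the limit.

If $R$ is a maximizer, the upper bound forces the integral to vanish. So there are $t_n\to1$ along which the integrand tends to zero. Take $\tau_n=1-t_n$, and use $B_t\le m$ together with the monotonicity of $\mathrm E\hat Q$. $\square$

The next lemma shows that extra information of size $o(n)$ does not help.

**Lemma 4.** *Let $m_i/n\to\delta_i$, with $0<\delta_1<\delta_2<1$. Let $R$ maximize $\Phi_{\delta_1}$, and put $Q_1=R(\delta_1I+R)^{-1}$. Let $\zeta$ be a random variable such that*

* *$\zeta$ includes the hint for $R$ at $m_1$;*
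* *$\mathrm{MI}(\mathbf S;\zeta\mid A_{m_1},\mathbf T)=o(n)$;*
* *given $\mathbf S$, the constraints $(a_j)_{j>m_1}$ are independent of $(\zeta,A_{m_1},\mathbf T)$.*

*Let $\hat Q_j,\Gamma_j,H_j$ correspond to $\mathcal D_j=\sigma(A_j,\mathbf T,\zeta)$, and put $H_j^0=\mathrm E[UU^\top\mid A_j,\mathbf T]$. For $j$ uniform on $\{m_1,\dots,m_2-1\}$, we have $\mathrm E\|H_j-H_j^0\|^2\to0$ and*
$$\limsup\mathrm E\big[\|\hat Q_j-Q_1\|_F^2+\|\Gamma_j\|_F^2\big]\le4\Big\{\frac{F(\delta_2)-F(\delta_1)}{\delta_2-\delta_1}-\kappa(Q_1)\Big\}. \tag{16}$$

*Proof.* Put $\iota_j=\mathrm{MI}(a_{j+1};\zeta\mid A_j,\mathbf T)$. By the chain rule and data processing,
$$\sum_{j=m_1}^{m_2-1}\iota_j\le\mathrm{MI}(\mathbf S;\zeta\mid A_{m_1},\mathbf T)=o(n).$$
Lemma 1 gives $\mathrm E\|H_j-H_j^0\|^2\le12\iota_j$, which proves the first claim. It also gives
$$K_n(j+1)-K_n(j)+\iota_j\ge\mathrm E\big[\kappa(\hat Q_j)+\tfrac14\|\Gamma_j\|_F^2\big].$$
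By Lemma 3, the average of the left side tends to the difference quotient in (16). On the right, apply (5) with $H_0=Q_1$. The linear term has expectation at least $-o(1)$, because $\mathrm E\hat Q_j\succeq Q_1-o(1)I$. $\square$

Adjoining a further hint to $\zeta$ preserves the hypotheses of Lemma 4. A hint is independent of everything else given $\mathbf S$, so it adds only $o(n)$ to the information.

### A.2 Proofs

Throughout, $m=n-1-p$. We call a quantity *small* if it tends to zero in probability when first $n\to\infty$ and then $\varepsilon\to0$.

**Proof of Theorem 1: uniqueness and part (a).** Apply Lemma 4 with $m_1=m$ and $\delta_2=\delta+\varepsilon$. For every maximizer $R$ we have $\kappa(Q_R)=F'(\delta)$, so the right side of (16) tends to zero with $\varepsilon$.

If $R$ and $R'$ are maximizers, include both hints in $\zeta$. Then $\hat Q_j-Q_R$ and $\hat Q_j-Q_{R'}$ are both small, so $R=R'$.

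Now let $\mathcal V$ be a function of $(W,\mathbf T,\zeta')$, where $\mathrm{MI}(\mathbf S;\zeta'\mid W,\mathbf T)=o(n)$. Draw the later constraints independently given $\mathbf S$, and let $\zeta$ consist of $\zeta'$ and the hint for $R_*$. Then $\mathcal V$ is $\mathcal D_j$-measurable.

By (8) and (16), $Q(\mathcal V)-\hat U_j^\top\Pi_{\mathcal V}\hat U_j$ is small. Moreover $\hat U_j^\top\Pi_{\mathcal V}\hat U_j\preceq\hat Q_j$, and $\hat Q_j-Q_*$ is small. Since $\mathcal V$ does not depend on $\varepsilon$,
$$Q(\mathcal V)\preceq Q_*+o_P(1)I. \tag{17}$$
Part (a) is the case in which $\zeta'$ is independent randomization. $\square$

**Proof of Theorem 1(b).** We prove a statement that will also serve for Theorem 3. Let $j_n/n\to\delta$, and let $\bar H$ be a symmetric matrix, computed from $(W_{j_n},\mathbf T)$, with $\|\bar H-H^0_{j_n}\|\to0$ in probability. We show that its leading $d$-dimensional eigenspace has overlap tending to $Q_*$, and that its eigenvalues behave as stated in Theorem 3.

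Apply Lemma 4 to the intervals $[\delta-2\varepsilon,\delta-\varepsilon]$ and $[\delta+\varepsilon,\delta+2\varepsilon]$. Denote the two random indices by $j_-$ and $j_+$. As $\varepsilon\to0$, the maximizers at the left endpoints tend to $R_*$, by compactness and uniqueness. The difference quotients tend to $F'(\delta)$, by convexity. Thus $\hat Q_{j_\pm}-Q_*$, $\|\Gamma_{j_\pm}\|_F$ and $\|H_{j_-}-H^0_{j_-}\|$ are small.

The matrices $H_j$ and $H_j^0$ are positive semidefinite with trace $d$. So their difference is small in Frobenius norm whenever it is small in operator norm. It follows that both $\mathrm E\|H^0_{j_-}\|_F^2$ and $\mathrm E\|H_{j_+}\|_F^2$ differ from $\|Q_*\|_F^2$ by small amounts.

The matrices $H^0_{j_-}$, $H^0_{j_n}$ and $H_{j_+}$ are conditional expectations of $UU^\top$ given increasing $\sigma$-fields. Therefore
$$\mathrm E\|H_{j_+}-H^0_{j_n}\|_F^2\le\mathrm E\|H_{j_+}\|_F^2-\mathrm E\|H^0_{j_-}\|_F^2,$$
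which is small. Hence $\eta=\|\bar H-\hat U_{j_+}\hat U_{j_+}^\top\|$ is small, and Weyl's inequality gives the claim on eigenvalues.

Let $\Pi$ project on the $d$ leading eigenvectors of $\bar H$. The remaining eigenvalues are at most $\eta$, so $\|(I-\Pi)\hat U_{j_+}\|^2\le2\eta$. By (8), $\Pi(U-\hat U_{j_+})$ is small. Thus $U^\top\Pi U-\hat Q_{j_+}$ is small, and $U^\top\Pi U\to Q_*$. Part (b) is the case $j_n=m$ and $\bar H=H_m^0$. $\square$

**Proof of Theorem 1(c).** The full affine group is not amenable, so the Hunt–Stein argument does not reduce (c) to (a). We apply that argument to the triangular subgroup, which leaves a flag of subspaces observed. We then choose the remaining parameters so that the flag is nearly uninformative.

*Step 1: a flag that carries little information.* Fix $\varepsilon\in(0,1/2)$ and put $\ell=\lfloor(1-\varepsilon)p\rfloor$. Let $\theta_k\sim N(0,s_k^2I_d)$ be independent, where
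$$s_k^2=\frac{(n-p)p}{n(p-k)^2}\quad(k\le\ell),\qquad s_k=0\quad(\ell<k\le p-d).$$
Let $\Xi$ be the $n\times p$ matrix whose $k$th column, for $k\le p-d$, is the $k$th noise variable plus $\mathbf S\theta_k$. Its last $d$ columns are $\mathbf S\Theta$, where $\Theta$ is an independent $d\times d$ standard normal matrix. Let $V_k$ be the span of the first $k$ columns of $\tilde\Xi$. Then $\mathcal F=(V_1,\dots,V_p)$ is a flag with $V_p=W$. We claim that
$$\limsup n^{-1}\mathrm{MI}(\mathbf S;\mathcal F\mid W,\mathbf T)=O(\varepsilon\log(1/\varepsilon)). \tag{18}$$

Compare $\mathcal F$ with a reference flag, obtained by drawing $W$ as before and then a uniform flag in $W$. The mutual information in (18) is at most the expected divergence between the two laws given $\mathbf S$. We expand this divergence by the chain rule in $k$. Put $D_k=\tilde{\mathbf S}^\top(I-\Pi_{V_k})\tilde{\mathbf S}$.

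Let $k\le p-d$. Modulo $V_{k-1}$, the space $V_k$ is spanned by a vector with two independent parts. One is a vector $\xi\in\mathbb R^d$ in the span of the residual scores. The other is orthogonal to that span, with uniform direction and length $\chi_\nu$. The two laws differ only in the following parameters:

* for $\mathcal F$, $\xi\sim N(0,I+s_k^2D_{k-1})$ and $\nu=\nu_1=n-k-d$;
* for the reference flag, $\xi\sim N(0,I)$ and $\nu=\nu_2=p-k+1-d$.

The $k$th divergence is therefore at most that between the two laws of $z=\xi/\chi_\nu$. The reference density of $z$ is
$$\frac{\Gamma((\nu_2+d)/2)}{\pi^{d/2}\,\Gamma(\nu_2/2)}(1+|z|^2)^{-(\nu_2+d)/2},$$
where $\Gamma(\cdot)$ is the gamma function. Bound the entropy of $z$ from below by conditioning on $\chi_{\nu_1}$, and use $\log(1+|z|^2)\le|z|^2$. With $B=(\nu_2/\nu_1)(I+s_k^2D_{k-1})$, the divergence is at most
$$\tfrac12(\mathrm{tr}\,B-d-\log\det B)+O\{(1+\mathrm{tr}\,B)/\nu_2\}. \tag{19}$$

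To evaluate $D_k$, write the first $k$ columns of $\tilde\Xi$ in an orthonormal basis of $E_n$ that begins with $U$. Let $L$ be the top $d\times k$ block. The bottom block $N$ is an independent $(n-1-d)\times k$ standard normal matrix. Woodbury's identity gives
$$U^\top(I-\Pi_{V_k})U=\{I+L(N^\top N)^{-1}L^\top\}^{-1}. \tag{20}$$

Suppose that $k\le\ell$ and that $k/n$ is bounded away from zero. By the law of large numbers,
$$\frac{LL^\top}n=\Big(\frac kn+\sum_{i\le k}s_i^2\Big)I+o_P(1)=\frac{k(n-k)}{n(p-k)}I+o_P(1).$$
The Wishart projection formula then gives $L(N^\top N)^{-1}L^\top=\frac k{p-k}I+o_P(1)$. So $D_k/n=(1-k/p)I+o_P(1)$, and $B\to I$ in probability.

For all $k\le\ell$, the matrix $B$ is bounded below by a positive multiple of $I$, and above by $I+O(1)\,\tilde{\mathbf S}^\top\tilde{\mathbf S}/n$, with constants depending on $\varepsilon$. By uniform integrability, the steps $k\le\ell$ contribute $o(n)$ in total.

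For $\ell<k\le p-d$, (19) is at most $\frac d2\log(n/\nu_2)+O(1)$. These steps contribute $O(n\varepsilon\log(1/\varepsilon))$.

The last $d$ steps compare the flags generated by $D^{1/2}\Theta$ and by $\Theta$, where $D=D_{p-d}$. Flags are unchanged by rescaling, so the divergence is at most $\frac{d^2}2\log(\|D\|\,\|D^{-1}\|)$. Both norms have polynomially bounded means, by (20) and the inverse moment bounds. So these steps contribute $O(\log n)$, and (18) follows.

Letting $\varepsilon=\varepsilon_n\to0$ slowly, we obtain $\mathrm{MI}(\mathbf S;\mathcal F\mid W,\mathbf T)=o(n)$.

*Step 2: hiding everything but the flag.* Consider the group of maps $\Xi\mapsto\mathbf 1b^\top+\Xi P$, with $P$ nonsingular and upper triangular. It acts transitively on the matrices with a given flag. So we can write $\Xi=\Xi_0\cdot g_\Xi$, where $\Xi_0$ is a function of $\mathcal F$.

The group is solvable and therefore has Reiter's property (Greenleaf, 1969). That is, for any compact set there is a probability measure whose left translates by elements of that set are all within $1/n$ of it in total variation. Choose a compact set containing $g_\Xi$ with probability at least $1-1/n$. Draw $g$ independently from the corresponding measure, and take $\mathbf X=\Xi\cdot g$.

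This is model (1) with random $(b,M)$, independent of the scores and the noise. The law of $(\mathbf S,\mathbf T,\mathbf X)$ is within $2/n$ of that of $(\mathbf S,\mathbf T,\Xi_0\cdot g)$. Thus (17) applies, with $\zeta'$ consisting of $\mathcal F$, $g$ and any randomization.

Finally, choose a value $(b_n,M_n)$ at which the expected positive part of $\lambda_{\max}(Q(\mathcal V)-Q_*)$ does not exceed its average. $\square$

**Proof of Theorem 2.** (a) By (9) and (10),
$$\sqrt{n/(n+1)}\;\hat\beta^\top(x_{n+1}-\bar x)=V^\top v/\chi=Cw+V^\top a/\chi .$$
Given everything except $a$, the vector $V^\top a$ is $N(0,I-CC^\top)$. Since $\chi/\sqrt n\to\sqrt\delta$ and $\sqrt n\,w-S_{n+1}\to0$ in probability, (4) follows.

Because $C^\top C\to Q_*\prec I$, the normal noise in (4) is uniformly nondegenerate. The approximation therefore also holds in total variation, jointly with $(C,Y_{n+1},T_{n+1})$. The linear Gaussian observation of $S$ in (4) has precision matrix
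$$\delta C^\top(I-CC^\top)^{-1}C=\delta\,C^\top C\,(I-C^\top C)^{-1}\to R_*.$$
The Bayes error depends on such an observation only through its precision matrix, and does so continuously. This proves (a).

(b) Apply Lemma 4 with $m_1=m$. Let $\zeta$ contain the hint for $R_*$, any randomization, and the permutation of the labels, which carries only $O(1)$ information. Letting $\delta_2\downarrow\delta$ slowly, we obtain $\sigma$-fields $\mathcal D\supseteq\sigma(A_m,\mathbf T,\zeta)$ with $\hat Q\to Q_*$ in probability and $\mathrm E\|\Gamma\|\to0$. By (10), the permuted prediction is a function of $\mathcal D$ and $(\chi,v,T_{n+1})$.

Apply Lemma 2 with $T'=(T_{n+1},Y_{n+1})$ as the auxiliary variable of the new observation, and with $\psi$ defined accordingly. This gives
$$\mathrm E\,\mathrm{KL}\big(\mathrm{law}(\chi,v,T'\mid\mathcal D)\,\|\,P_0\big)\le\psi(Q_*)+o(1).$$
Let $h=O^\top v$, as in that lemma. By (15) and $Q_*\prec I$, the law of $(h,T')$ given $\mathcal D$ converges in total variation, in probability, to that of $(h_{Q_*},(T,Y))$. By lower semicontinuity, the marginal $(h,T')$ already accounts for at least $\psi(Q_*)-o(1)$ of the expected divergence.

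By the chain rule and Pinsker's inequality, the law of $(\chi,v)$ given $(h,T',\mathcal D)$ is therefore within $o(1)$, in expected total variation, of its $P_0$-law given $h$. The latter does not involve $T'$.

So the prediction can be simulated from $(h,T_{n+1},\mathcal D)$, with an $o(1)$ change in its error. The variable $h_{Q_*}$ observes $S$ with precision $R_*$, so that error is at least $e_*-o(1)$. $\square$

**Proof of Proposition 1.** Expand the density in Remark 1 in Hermite polynomials, using an eigenbasis of $R$. The terms of degrees one and two vanish. Those of degree $k$ are damped by a factor of at most $\|R\|^{k/2}$. By Assumption A the expansion is square summable for small $R$. Bounding the divergence by the $\chi^2$-divergence gives $J(R)=O(\|R\|^3)$.

For $0\le r\le1$,
$$\frac12\log(1+r)-\frac\delta2\log\Big(1+\frac r\delta\Big)=\int_0^r\frac{\gamma t\,dt}{2(1+t)(\delta+t)}\ge\frac{\gamma r^2}{16}.$$
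By (3), there is therefore a $c_0>0$ such that $\Phi_\delta(R)<0$ whenever $0<\|R\|\le c_0\gamma$.

Conditioning on the label gives $\mathcal I(R)\ge\frac12\log(1+c_1\|R\|)$ for some $c_1>0$. For small $\delta$, this exceeds $\frac{d\delta}2\log(1+\|R\|/\delta)$ for all $\|R\|\ge c_0/2$. Hence $\gamma_c<1$. As $\gamma\to0$, $\Phi_\delta(I)\to J(I)$, which is positive because $S$ is not normal. Hence $\gamma_c>0$.

For $\gamma>\gamma_c$, $F$ vanishes near $\delta$. It is then differentiable there, and the unique maximizer is $0$. For $\gamma_c/2\le\gamma<\gamma_c$ we have $F(\delta)>0$, so every maximizer has norm greater than $c_0\gamma_c/2$. For smaller $\gamma$, every maximizer satisfies $\frac12\mathrm{tr}\,R\ge F(\delta)\ge F(1-\gamma_c/2)>0$. $\square$

**Proof of Theorem 3.** Let $P$ be the true law of $\mathbf S$, and let $\bar P$ be its prior predictive law. Consider the ball of radius $1/n$ about the true mixture parameter. Its prior mass is at least $n^{-O(1)}$. By the log-sum inequality, each mixture in it has divergence $O(1/n)$ from the truth. Restricting the prior to this ball and applying Jensen's inequality gives $\mathrm{KL}(P\|\bar P)=O(\log n)$.

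By data processing and the chain rule,
$$\sum_{j<m}\mathrm E\,\mathrm{KL}\big(P(a_{j+1}\mid A_j)\,\|\,\bar P(a_{j+1}\mid A_j)\big)=O(\log n).$$
Appending $k$ noise variables turns $W_m$ into $W_{m-k}$. So the second part of Lemma 1, averaged over $k$, gives
$$\mathrm E\|\bar H-H^0_{m-k}\|^2=O(n^{-1/2}\log n).$$
The statement established in the proof of Theorem 1(b) now gives the limits of the eigenvalues. It also shows that the leading eigenspace of $\bar H$ has overlap tending to $Q_*$.

The columns of $U$ lie in $W$, so projecting this eigenspace on $W$ can only increase its overlap. Theorem 1(a) supplies the matching upper bound. $\square$

## References

Aizenman, M., Sims, R. and Starr, S. L. (2003). Extended variational principle for the Sherrington–Kirkpatrick spin-glass model. *Physical Review B* 68, 214403.

Anderson, P., Bafna, M., Buhai, R.-D., Kothari, P. K. and Steurer, D. (2024). Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.

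Aubin, B., Maillard, A., Barbier, J., Krzakala, F., Macris, N. and Zdeborová, L. (2018). The committee machine: computational to statistical gaps in learning a two-layers neural network. *NeurIPS*.

Bandeira, A. S., Kunisky, D. and Wein, A. S. (2020). Computational hardness of certifying bounds on constrained PCA problems. *ITCS*.

Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. *IEEE Transactions on Information Theory* 64.

Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborová, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. *Proceedings of the National Academy of Sciences* 116.

Carpentier, A. and Verzelen, N. (2026). Low-degree lower bounds for clustering in moderate dimension. arXiv:2602.23023.

Chang, W.-C. (1983). On using principal components before separating a mixture of two multivariate normal distributions. *Applied Statistics* 32.

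Coja-Oghlan, A., Krzakala, F., Perkins, W. and Zdeborová, L. (2018). Information-theoretic thresholds from the cavity method. *Advances in Mathematics* 333.

Cook, R. D. and Forzani, L. (2009). Likelihood-based sufficient dimension reduction. *Journal of the American Statistical Association* 104.

Davis, D., Díaz, M. and Wang, K. (2021). Clustering a mixture of Gaussians with unknown covariance. arXiv:2110.01602.

Greenleaf, F. P. (1969). *Invariant Means on Topological Groups and Their Applications*. Van Nostrand.

Guerra, F. (2003). Broken replica symmetry bounds in the mean field spin glass model. *Communications in Mathematical Physics* 233.

Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Transactions on Information Theory* 51.

Lelarge, M. and Miolane, L. (2019). Fundamental limits of symmetric low-rank matrix estimation. *Probability Theory and Related Fields* 173.

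Lesieur, T., De Bacco, C., Banks, J., Krzakala, F., Moore, C. and Zdeborová, L. (2016). Phase transitions and optimal algorithms in high-dimensional Gaussian mixture clustering. *Allerton Conference*.

Li, K.-C. (1991). Sliced inverse regression for dimension reduction. *Journal of the American Statistical Association* 86.

Miolane, L. (2017). Fundamental limits of low-rank matrix estimation: the non-symmetric case. arXiv:1702.00473.

Muirhead, R. J. (1982). *Aspects of Multivariate Statistical Theory*. Wiley.

Payaró, M. and Palomar, D. P. (2009). Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. *IEEE Transactions on Information Theory* 55.

Raftery, A. E. and Dean, N. (2006). Variable selection for model-based clustering. *Journal of the American Statistical Association* 101.

Raudys, Š. and Young, D. M. (2004). Results in statistical discriminant analysis: a review of the former Soviet Union literature. *Journal of Multivariate Analysis* 89.

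Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Transactions on Information Theory* 65.

Reimann, P. and Van den Broeck, C. (1996). Learning by examples from a nonuniform distribution. *Physical Review E* 53.

Scrucca, L. (2010). Dimension reduction for model-based clustering. *Statistics and Computing* 20. arXiv:1508.01713.
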